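\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}

\title{Taking the Dimension out of the Yomdin--Newhouse Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that smooth dissipative systems with infinitely many degrees of freedom have zero tail entropy. This extends the theorems of Yomdin, Newhouse and Buzzi from compact manifolds to attractors of parabolic equations and, with entropy taken per unit volume, to coupled map lattices of any coupling strength and reaction--diffusion systems on $\R^d$. All these systems therefore have measures of maximal entropy. One example is the two-dimensional Navier--Stokes system at any Reynolds number.

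The main tool is a covering estimate for the common zeros of many smooth functions, whose cost is polynomial in the number of functions. In this it resembles the Novikov--Zack form of the Yomdin--Gromov lemma.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The Yomdin--Newhouse Theorem}
We write $|\cdot|$ for the maximum norm on $\R^\ell$ and $\Z^\ell$, and $|\cdot|_2$ for the Euclidean norm. Derivatives are measured by their operator norms. For a subset $X$ of a metric space, $\cov(X,\delta)$ is the least number of sets of diameter at most $\delta$ that cover $X$. The symbol $O_a(1)$ stands for a positive constant depending only on $a$.

Fix an integer $d\geq0$, the number of unbounded space directions, and put $Q_R=\{1,\dots,R\}^{d+1}$. The last coordinate is time. The case $d=0$ is that of a single map.

\begin{defn}
Let $(T^g)_{g\in\N^{d+1}}$ be a continuous action on a compact metric space $(K,\dd)$. Put $\dd_R(x,y)=\max_{g\in Q_R}\dd(T^gx,T^gy)$, and let $B_R(z,\eps)$ be the closed $\dd_R$-ball. With covering numbers taken for $\dd_R$, set
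\[
h^*(T,\eps)=\lim_{\delta\to0}\limsup_{R\to\infty}\frac1{|Q_R|}\sup_{z\in K}\log\cov(B_R(z,\eps),\delta).
\]
The \emph{tail entropy} is $h^*(T)=\lim_{\eps\to0}h^*(T,\eps)$.
\end{defn}

This invariant goes back to Bowen \cite{Bo} and Misiurewicz \cite{M2}. The metric entropy $h(\mu)$ and the topological entropy are also normalized by $|Q_R|$.

\begin{thm}[Yomdin \cite{Y}, Newhouse \cite{N}, Buzzi \cite{Bz}]\label{thm:classical}
Let $T$ be a $C^r$ self-map of a compact manifold $K$. Then $h^*(T)\leq\frac{\dim K}{r}\log^+\|DT\|$. If $T$ is $C^\infty$, then $\mu\mapsto h(\mu)$ is upper semicontinuous and $T$ has a measure of maximal entropy.
\end{thm}

\begin{rem}
For finite $r$ there may be no measure of maximal entropy \cite{M1}, and the order $1/r$ is optimal \cite{Bz}. For finer results in finite smoothness see \cite{DM,Bu} and the recent papers \cite{BLT,LY}. All of them concern finite-dimensional manifolds.
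\end{rem}

We address the problem of whether Theorem \ref{thm:classical} holds with infinitely many degrees of freedom. To our knowledge this has been open in both of the standard settings.

The first setting is that of dissipative evolution equations in bounded domains. Lyapunov exponents, horseshoes and the entropy formula are available there \cite{Ru,LiY,BY}. However, Theorem \ref{thm:classical} cannot be applied on an inertial manifold. Such a manifold is in general not $C^2$ \cite{CLS}, and the attractor of a smooth abstract parabolic equation need not lie in any finite-dimensional Lipschitz manifold \cite{EKZ}.

The second setting is that of spatially extended systems. Equilibrium states have been constructed for weakly coupled lattices of expanding or hyperbolic maps \cite{BS,JP}. For the Ginzburg--Landau equation, the entropy per unit volume is finite \cite{CE} and can be positive \cite{TZ}. Here even the unstable directions form an infinite-dimensional space. Yomdin's argument would need a version of the algebraic lemma \cite{G} whose constants are only exponential in the number of sites.

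\subsection{Polynomial dependence on the number of functions}
We are motivated in part by the following result, which we state in its semialgebraic case.

\begin{thm}[Novikov--Zack \cite{NZ}]\label{thm:NZ}
Let $f_1,\dots,f_q:(0,1)^\ell\to(0,1)$ be semialgebraic of complexity at most $D$. Then $(0,1)^\ell$ is covered by the images of $(2Dq)^{O_{\ell,r}(1)}$ charts $\phi$ such that $\phi$ and all the $f_j\circ\phi$ have $C^r$ norm at most $1$.
\end{thm}

Treating the functions one after another would give a bound exponential in $q$. In \cite[Section 4]{NZ} they are treated together. On each piece one selects the function with the largest derivative and reparametrizes by its inverse, which controls the first derivatives of all the others.

We cannot quote Theorem \ref{thm:NZ}, because our number of variables is unbounded. We prove a covering estimate instead, in which the largest minor plays a role similar to that of the largest derivative. This is statement $F_r$ of Theorem \ref{thm:reform}. It covers the zeros of $q$ functions of $\ell$ variables at a cost $(2\ell q)^{O_r(1)n}$, where $n$ counts only the directions in which the linearized equations nearly degenerate. We apply it to the equations of motion in a space-time block, at each of infinitely many scales. A cost exponential in $q$ would lose a fixed amount of entropy at every scale, whereas the polynomial costs are summable.

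\subsection{Dissipative systems and the Main Result}
Let $E$ be a real Banach space, and let $\mathbf E=\ell^\infty(\Z^d,E)$ with the shifts $(\tau^ix)_j=x_{i+j}$. For $\alpha>0$ put
\[
\dd(x,y)=\sup_{j\in\Z^d}e^{-\alpha|j|}\|x_j-y_j\|.
\]
On bounded sets this metric induces the product topology. For $d=0$ we have $\mathbf E=E$ with its usual metric.

\begin{defn}\label{defn:diss}
Let $A,M\geq1$, $\alpha>0$, $0<\theta<1$, and let $\Pi:E\to E$ be a bounded operator of finite rank $p\geq1$. Let $K\subset\mathbf E$ be nonempty, shift invariant and $\dd$-compact, with norm diameter at most $M$. Let $U$ be its open $1/M$-neighborhood in the norm of $\mathbf E$. Let $T:U\to\mathbf E$ commute with the shifts and satisfy $T(K)\subset K$. We call $(T,K)$ a \emph{dissipative system of class $C^r$} if the following holds.
\begin{enumerate}
\item $T$ is $C^r$, and its derivatives of orders $1,\dots,r$ are bounded by $M$.
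\item For $x,y\in U$ with $\dd(x,y)\leq1/M$,
\begin{align}
\|(Tx)_0-(Ty)_0\|&\leq A\,\dd(x,y),\label{eq:lip}\\
\|(1-\Pi)((Tx)_0-(Ty)_0)\|&\leq\theta\,\dd(x,y).\label{eq:flat}
\end{align}
\end{enumerate}
We call $\mathcal D=(d,A,\alpha,\theta,\Pi)$ the \emph{data} of the system. The system is of class $C^\infty$ if it is of class $C^r$ for every $r$, with the same data and with $M=M_r$.
\end{defn}

Inequality \eqref{eq:flat} is the usual damping of high modes. It is automatic when $\dim E<\infty$, with $\Pi=1$. The semigroup $\N^{d+1}$ acts on $K$ by $T^{(i,k)}=\tau^iT^k$. Invariant measures and entropies refer to this action.

\begin{thm}\label{thm:main}
Let $(T,K)$ be a dissipative system of class $C^r$, where $r\geq2$ is an integer. There is $C=O_{\mathcal D,r,M}(1)$ such that for $\eps\leq1/C$,
\[
h^*(T,\eps)\leq\frac{O_{\mathcal D}(1)}{r}+C\,\frac{\log\log(1/\eps)}{\sqrt{\log(1/\eps)}}.
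\]
In particular, $h^*(T)=0$ for every dissipative system of class $C^\infty$.
\end{thm}

No hyperbolicity, injectivity, spectral gap or smallness of the coupling is assumed.

\begin{cor}\label{cor:main}
For dissipative systems of class $C^\infty$ the following holds.
\begin{enumerate}
\item The function $\mu\mapsto h(\mu)$ is finite and upper semicontinuous. Every continuous potential has an equilibrium state. In particular there is a measure of maximal entropy.
\item Let $(T_\lambda,K_\lambda)$ be a family over a compact metric space, with common $\mathcal D$ and $M_r$. Suppose that $\mathcal K=\{(\lambda,x):x\in K_\lambda\}$ is compact and that $(\lambda,x)\mapsto T_\lambda x$ is continuous on it, with respect to $\dd$. Then the topological entropy is upper semicontinuous in $\lambda$.
\item If $d=0$ and $T(K)=K$, then $T|_K$ is a factor of a subshift on finitely many symbols, by a map that preserves the entropy of every invariant measure.
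\end{enumerate}
\end{cor}

\begin{rem}
Condition \eqref{eq:flat} cannot be dropped, even for linear maps of a Hilbert space and finite-dimensional $K$. Let $f$ be a diffeomorphism of a compact submanifold of $\R^p$ with no measure of maximal entropy \cite{M1}. For large $c$, the familiar embedding $x\mapsto(c^{-k}f^kx)_{k\geq0}$ into $\ell^2$ is bi-Lipschitz. It conjugates $f$ to a restriction of $c$ times the backward shift.
\end{rem}

\subsection{Applications of the Main Result}
\begin{ex}[Maps of a Hilbert space]\label{ex:hilbert}
Let $d=0$, and let $T$ be $C^\infty$ near a compact invariant subset $K$ of a Hilbert space. Suppose that $DT(x)$ has essential norm less than $1$ for all $x\in K$, for instance that it is compact. Then $(T,K)$ is dissipative of class $C^\infty$.

Indeed, for each $x\in K$ there is an orthogonal projection $\Pi_x$ of finite rank with $\|(1-\Pi_x)DT\|\leq\theta_x<1$ near $x$. Take a finite subcover, and let $\Pi$ project onto the sum of the corresponding ranges. Every derivative of $T$ is bounded on some uniform neighborhood of $K$. Now \eqref{eq:lip} and \eqref{eq:flat} follow from the mean value inequality.
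\end{ex}

\begin{ex}[Navier--Stokes]
Consider $\dot u+Lu=G(u)$, where $L$ is positive and self-adjoint with compact resolvent on a Hilbert space $\mathcal H$, and $G:D(L^\gamma)\to\mathcal H$ is $C^\infty$ for some $0\leq\gamma<1$. Near a compact invariant subset of $D(L^\gamma)$, the time-one map is $C^\infty$, also in parameters, and has compact derivative \cite[Chapter 3]{H}. So Example \ref{ex:hilbert} applies.

With $\gamma=3/4$ this includes the Navier--Stokes system on the two-torus (with zero mean) or in a smooth bounded planar domain, with any positive viscosity and any steady force $\lambda f$, $f\in\mathcal H$. See \cite{T} for its global attractor. This attractor therefore carries a measure of maximal entropy, and its topological entropy is upper semicontinuous in $\lambda$. Averaging over one unit of time makes the measure invariant under the semiflow.
\end{ex}

\begin{ex}[Coupled map lattices]
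Let $X$ be a compact manifold, $W\subset\Z^d$ a finite set and $\varphi:X^W\to X$ any $C^\infty$ map. Define $T$ on $K=X^{\Z^d}$ by $(Tx)_i=\varphi((x_{i+j})_{j\in W})$. Embed $X$ in $E=\R^p$, extend $\varphi$ smoothly with compact support, and take $\Pi=1$. Then $(T,K)$ is dissipative of class $C^\infty$. Thus every smooth coupled map lattice of finite range has a measure of maximal space-time entropy.
\end{ex}

\begin{ex}[Equations on $\R^d$]
Consider $\partial_tu=a\Delta u+G(u)$ for vector-valued $u$ on $\R^d$. Here $G$ is $C^\infty$, and the eigenvalues of the constant matrix $a$ have positive real parts. The complex Ginzburg--Landau equation is of this form. Let $K$ consist of the values at $t=0$ of the solutions on $\R^d\times\R$ with $|u|\leq b$, and assume that it is nonempty. By parabolic regularity $K$ is compact in the locally uniform topology.

Cut $G$ off outside $|u|\leq b+1$, and take $E=L^\infty([0,1)^d)$, so that $\mathbf E=L^\infty(\R^d)$. Duhamel's formula and the Gaussian bounds on the heat kernel show that the time-one map has bounded derivatives of every order. They also give $\|Tx-Ty\|_{C^1([0,1]^d)}\leq A\,\dd(x,y)$ with $\alpha=1$. Hence \eqref{eq:flat} holds when $\Pi$ averages over the cubes of a fine grid. So $K$ carries a measure of maximal entropy per unit volume.
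\end{ex}

\subsection{Structure of this paper}
Section 2 collects standard tools and deduces Corollary \ref{cor:main} from Theorem \ref{thm:main}. In Section 3 we replace a Bowen ball by the approximate solutions of a finite triangular system of equations. We then reformulate the main result as three statements $F_r$, $B_r$ and $S_r$. Section 4 proves $F_r$, and Sections 5 and 6 prove the steps $F_r\to B_r$ and $B_r\to S_r$.

\section{Preliminary results}
\subsection{Dominant minors}
\begin{defn}
Let $L$ be a real matrix with $q$ rows, and let $s>0$. We write $\rk_sL$ for the number of singular values of $L$ that are at least $s$, and put $\df_sL=q-\rk_sL$.
\end{defn}

\begin{rem}\label{rem:def}
The number $\df_sL$ is the largest dimension of a subspace of $\R^q$ whose nonzero vectors satisfy $|L^{\mathsf T}v|_2<s|v|_2$. It does not increase when rows are deleted, and it is additive over the blocks of a block diagonal matrix. If $\|L-L'\|_2\leq s$, then $\df_sL'\leq\df_{2s}L$.
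\end{rem}

The next lemma is analogous to choosing the largest derivative. Submatrices of maximal volume are a classical tool, see for example \cite{GTZ}.

\begin{lem}\label{lem:minor}
A $q\times\ell$ matrix $L$ with $\rk_sL\geq k\geq1$ has a $k\times k$ submatrix all of whose singular values are at least $s/(q\ell)$.
\end{lem}
\begin{proof}
Suppose first that $\ell=k$. Choose the set $I$ of $k$ rows with the largest minor in absolute value. By Cramer's rule $L=XL_I$, where the entries of $X$ are at most $1$ in absolute value. So the singular values of $L_I$ are at least $s/\sqrt{qk}$.

In general, apply this to $LW$, where the columns of $W$ are the first $k$ right singular vectors of $L$. We get $I$ such that the $k$ singular values of $L_IW$, and hence of $L_I$, are at least $s/\sqrt{qk}$. Now apply the first case to $L_I^{\mathsf T}$, and use $k\leq\sqrt{q\ell}$.
\end{proof}

\subsection{Inverse functions}
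\begin{lem}\label{lem:ift}
Let $r\geq2$ and $H,\kappa\geq1$. Let $G:\{|y-a|<1/H\}\subset\R^k\to\R^k$ be $C^r$, with derivatives of orders $1,\dots,r$ bounded by $H$, and let $\|DG(a)^{-1}\|\leq\kappa$. Then on $B=\{|y-a|\leq1/(2H\kappa)\}$ we have
\[
\|DG(y)^{-1}\|\leq2\kappa,\qquad |y-y'|\leq2\kappa|G(y)-G(y')|.
\]
Moreover, $G(B)$ contains the ball of radius $1/(4H\kappa^2)$ around $G(a)$. On this ball the derivatives of $G^{-1}$ of orders $1,\dots,r$ are at most $(2H\kappa)^{O_r(1)}$.
\end{lem}
\begin{proof}
The map $y\mapsto y-DG(a)^{-1}(G(y)-b)$ has derivative of norm at most $1/2$ on $B$. It maps $B$ into itself when $|b-G(a)|\leq1/(4H\kappa^2)$. This gives all the claims except the last, which follows by differentiating $G\circ G^{-1}=\mathrm{id}$.
\end{proof}

\subsection{Covering regular zeros}
The following is an estimate of Vitushkin type, see \cite{YC}. We include the proof because the dependence on $n$ matters.

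\begin{lem}\label{lem:zeros}
Let $n\geq1$ and $0\leq m\leq n$. Let $P:\R^n\to\R^{n-m}$ be polynomial of degree at most $r$, and let $V$ be the set of zeros of $P$ at which $DP$ is onto. Then for $0<\eta\leq a$,
\[
\cov(V\cap[-a,a]^n,\eta)\leq(2n)^{O_r(1)n}(a/\eta)^m.
\]
\end{lem}
\begin{proof}
The case $m=n$ is trivial. Otherwise, since $V$ is an $m$-dimensional manifold, we can translate the grid of mesh $\eta$ so that its flats of codimension greater than $m$ miss $V$. Consider the finitely many closed cubes of the grid that meet $[-a,a]^n$. For small $c>0$, each of them that meets $V$ also meets the closed set
\[
V_c=\{P=0,\ \det(DP\,DP^{\mathsf T})\geq c\}\subset V.
\]
For such a cube, choose a face of least dimension that meets $V_c$, possibly the cube itself. Let $\Gamma$ be the flat it spans, so that $\Gamma$ has codimension at most $m$. The relative boundary of the face misses $V_c$. Its relative interior therefore contains a connected component of $V_c\cap\Gamma$, and this component determines the face.

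At most $2^n(5a/\eta)^m$ flats occur, and a face belongs to at most $2^n$ cubes. Finally, $V_c\cap\Gamma$ is a projection of a real algebraic set defined in degree at most $2rn$ in at most $n+1$ variables. By Milnor's bound \cite{Mi} it has at most $(4rn)^{n+1}$ components. The product of these three numbers gives the claim.
\end{proof}

\subsection{Tail entropy and semicontinuity}
For $d=0$ the next lemma is classical \cite{Bo,M2}.

\begin{lem}\label{lem:bowen}
If $\xi$ is a finite Borel partition of $K$ into sets of diameter at most $\eps$, then $h(\mu)\leq h(\mu,\xi)+h^*(T,\eps)$ for every invariant $\mu$.
\end{lem}
\begin{proof}
Write $\xi^R=\bigvee_{g\in Q_R}(T^g)^{-1}\xi$. It is enough to bound $h(\mu,\eta)$ for finite partitions $\eta$ with $\mu$-null boundaries. Let $W_\delta$ be the set of points within distance $\delta$ of two different atoms of $\eta$. Let $\eta_\delta$ consist of $K\setminus W_\delta$ and the traces of the atoms of $\eta$ on $W_\delta$. Then $H_\mu(\eta_\delta)\to0$ as $\delta\to0$.

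Split each atom of $\xi^R$ into at most $c_R=\sup_z\cov(B_R(z,\eps),\delta)$ Borel sets of $\dd_R$-diameter at most $\delta$. The join of the resulting partition with $\eta_\delta^R$ refines $\eta^R$. Hence
\[
H_\mu(\eta^R)\leq H_\mu(\xi^R)+\log c_R+|Q_R|H_\mu(\eta_\delta).
\]
Divide by $|Q_R|$, and let $R\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main} from Theorem \ref{thm:main}]
Finiteness follows from Lemma \ref{lem:bowen}. Consider a family as in (2), possibly with one member. Let invariant measures $\mu_j$ on $K_{\lambda_j}$ converge, as measures on $\mathcal K$, to $\mu$. Choose a finite partition $\xi$ of $\mathcal K$ of diameter at most $\eps$ with $\mu$-null boundaries. The function $\nu\mapsto h(\nu,\xi)=\inf_R|Q_R|^{-1}H_\nu(\xi^R)$ is upper semicontinuous at $\mu$. So Lemma \ref{lem:bowen} gives
\[
\limsup_jh(\mu_j)\leq h(\mu)+\sup_\lambda h^*(T_\lambda,\eps).
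\]
The last term tends to $0$ with $\eps$, by Theorem \ref{thm:main}. Items (1) and (2) now follow from the compactness of the set of invariant measures and the variational principle \cite{M3}. Item (3) holds for every continuous surjection of a compact metric space with zero tail entropy \cite{BFF,D}.
\end{proof}

\section{Causal systems}
\subsection{Definition}
Let $Q=Q_R$. For $g\in\Z^{d+1}$, let $\partial(g)$ be the distance from $g$ to $\Z^{d+1}\setminus Q$.

\begin{defn}\label{defn:causal}
A \emph{causal system} on $Q$ with constants $(p,A,\beta,M)$ is a $C^r$ map
\[
\Psi:\{w\in(\R^p)^Q:|w|<1/M\}\to(\R^p)^Q
\]
with the following properties.
\begin{enumerate}
\item Its derivatives of orders $1,\dots,r$ are bounded by $M$.
\item $|\Psi_g(w)-\Psi_g(w')|\leq A\max_{h\in Q}e^{-\beta|g-h|}|w_h-w'_h|$ for all $g\in Q$.
\item $\Psi_{(i,k)}(w)$ depends only on the $w_{(j,l)}$ with $l<k$.
\end{enumerate}
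We put $\Phi(w)=w-\Psi(w)$ and define the set of \emph{approximate solutions}
\[
Z(\eps)=\{w:|w|\leq\eps,\ |\Phi_g(w)|\leq Me^{-\beta\partial(g)}\text{ for all }g\in Q\}.
\]
\end{defn}

\subsection{Small singular values}
Put $\Lambda=1+pA\sum_{g\in\Z^{d+1}}e^{-\beta|g|}$.

\begin{lem}\label{lem:det}
For every $w$, the singular values $s_1,\dots,s_{p|Q|}$ of $D\Phi(w)$ satisfy
\[
\sum_a\log^+(1/s_a)\leq p|Q|\log\Lambda.
\]
\end{lem}
\begin{proof}
By (2), the entries of $D\Psi$ that link the sites $g$ and $h$ are at most $Ae^{-\beta|g-h|}$ in absolute value. The Schur test gives $s_a\leq\Lambda$. By (3), $D\Phi$ is triangular with ones on the diagonal, so $\prod s_a=1$. Hence $\sum\log^+(1/s_a)=\sum\log^+s_a$.
\end{proof}

\begin{rem}
This use of a determinant is borrowed from Craig--Simon \cite{CS} and L\"uck \cite{L}. We will charge entropy at small scales to small singular values. In low dimensions, the related idea of charging it to small derivatives is due to Downarowicz--Maass \cite{DM} and Burguet \cite{Bu}.
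\end{rem}

\subsection{Eliminating the high modes}
The construction below is the method of determining modes \cite{FP}, in the form of an equation with memory as in \cite{KS}.

\begin{prop}\label{prop:modes}
Let $(T,K)$ be a dissipative system of class $C^r$. There are positive constants $A',\beta$ depending only on $\mathcal D$, and $M',\eps_0$ depending only on $\mathcal D,r,M$, with the following property. For every $R$, $z\in K$ and $\eps\leq\eps_0$, there are a causal system on $Q=Q_R$ with constants $(p,A',\beta,M')$ and a map $w:B_R(z,\eps)\to Z(M'\eps)$ such that
\begin{equation}\label{eq:determine}
\dd(T^gx,T^gx')\leq M'\bigl(|w(x)-w(x')|+e^{-\beta\partial(g)}\bigr),\qquad g\in Q.
\end{equation}
\end{prop}
\begin{proof}
In this proof $C$ denotes constants $O_{\mathcal D,r,M}(1)$. Identify the range of $\Pi$ with $\R^p$, and let $\Pi$ act on $\mathbf E$ site by site. Choose $0<\beta\leq\alpha$ with $\theta':=\theta e^\beta<1$. For $g=(i,k)$ and $h=(j,k-1)$ we have
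\begin{equation}\label{eq:weights}
e^{-\alpha|i-j|}\leq e^\beta e^{-\beta|g-h|}.
\end{equation}

\emph{The system.} Put $z_k=T^kz$ and $f_k(u)=T(z_{k-1}+u)-z_k$. Extend a small $w\in(\R^p)^Q$ by zero outside $Q$, and let $w_k\in\mathbf E$ be its slice at time $k$. Define
\[
u_0=0,\qquad u_k=w_k+(1-\Pi)f_k(u_{k-1}),\qquad\Psi_{(i,k)}(w)=\Pi f_k(u_{k-1})_i.
\]
By \eqref{eq:flat}, the map $(1-\Pi)f_k$ is $\theta$-Lipschitz on the ball of radius $1/(2M)$ in $\mathbf E$, and it vanishes at $0$. So $\|u_k\|\leq\max_l\|w_l\|/(1-\theta)$, and the recursion is defined for $|w|<1/C$.

For $1\leq j\leq r$, the derivative $D^ju_k$ with respect to $w$ equals $(1-\Pi)Df_k\cdot D^ju_{k-1}$ plus terms bounded in terms of the derivatives of lower order. The first factor has norm at most $\theta$. Induction on $j$ therefore bounds $D^ju_k$ independently of $k$ and $R$. This gives item (1) of Definition \ref{defn:causal}, and item (3) is clear.

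For item (2), write $u_{(i,k)}=(u_k)_i$, let $u'$ correspond to $w'$, and put $b(g)=\max_he^{-\beta|g-h|}\|w_h-w'_h\|$. Then $b(h)\leq e^{\beta|g-h|}b(g)$. By \eqref{eq:flat}, \eqref{eq:weights} and induction on time,
\begin{equation}\label{eq:memory}
\|u_g-u'_g\|\leq b(g)+\frac{\theta'b(g)}{1-\theta'}=\frac{b(g)}{1-\theta'}.
\end{equation}
Together with \eqref{eq:lip} this gives (2), with a constant $A'$ depending only on $\mathcal D$.

\emph{The map $w$.} For $x\in B_R(z,\eps)$ put $v_{(i,k)}=(T^kx-z_k)_i$, and define $w(x)_g=\Pi v_g$ for $g\in Q$. Then $|w(x)|\leq C\eps$. Let $u$ correspond to $w=w(x)$, and put $a_g=\|v_g-u_g\|$ on $\Z^d\times\{0,\dots,R\}$. We have $a_g\leq2M$ everywhere, and $a_g\leq C\eps$ on $Q$. For $g=(i,k)\in Q$, set
\[
\Delta_g=\bigl(T(T^{k-1}x)-T(z_{k-1}+u_{k-1})\bigr)_i.
\]
Then $v_g-u_g=(1-\Pi)\Delta_g$ and $\Phi_g(w)=\Pi\Delta_g$.

Choose $R_0\geq1$ with $2Me^{-\alpha R_0}\leq1/M$. If $\partial(g)>R_0$ and $\eps_0$ is small, then the two arguments of $T$ in $\Delta_g$, shifted by $\tau^i$, are at $\dd$-distance at most $1/M$. So \eqref{eq:lip} and \eqref{eq:flat} apply and give
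\[
a_g\leq\theta'\sup_he^{-\beta|g-h|}a_h,\qquad|\Phi_g(w)|\leq C\sup_he^{-\beta|g-h|}a_h,
\]
where $h$ runs over the sites at time $k-1$. Since $\partial$ is $1$-Lipschitz, induction on time yields
\begin{equation}\label{eq:shadow}
a_g\leq2Me^{\beta R_0}e^{-\beta\partial(g)},
\end{equation}
the case $\partial(g)\leq R_0$ being trivial. It follows that $|\Phi_g(w)|\leq Ce^{-\beta\partial(g)}$ on $Q$. Thus $w(x)\in Z(M'\eps)$ for large $M'$.

Finally, \eqref{eq:memory} and \eqref{eq:shadow} give $\|v_h-v'_h\|\leq C(|w(x)-w(x')|+e^{-\beta\partial(h)})$ at every site $h$. As $\beta\leq\alpha$, this implies \eqref{eq:determine}.
\end{proof}

\subsection{The main result reformulated}
The letters $F$, $B$ and $S$ stand for functions, blocks and solutions.

\begin{thm}\label{thm:reform}
Let $r\geq2$.

\smallskip\noindent
$F_r$: There is $C=O_r(1)$ with the following property. Let $\ell,q\geq1$ and $H\geq\max(2,\ell,q)$. Let $f:\{|y|<1/H\}\subset\R^\ell\to\R^q$ be $C^r$, with derivatives of orders $1,\dots,r$ bounded by $H$. Put $n=\ell-\rk_{1/H}Df(0)$. Then for $0<\rho\leq H^{-C}$ and every integer $m\geq0$, the set
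\[
Y_m=\{y:\ |y|\leq\rho,\ |f(y)|\leq\rho^r,\ \rk_{\rho^{r/3}}Df(y)\geq\ell-m\}
\]
satisfies $\cov(Y_m,\rho^{5/4})\leq(2\ell q)^{Cn}\rho^{-m/3}$.

\smallskip\noindent
In the next two statements $\Psi$ is any causal system on $Q=Q_R$, and $C=O_{d,r,p,A,\beta,M}(1)$.

\smallskip\noindent
$B_r$: Let $t\geq C$ and $R\geq2t^4$. Let $Y\subset Z(1/(2M))$ have diameter at most $e^{-t}$, and suppose that $\df_{2e^{-rt/3}}D\Phi\leq\nu$ on $Y$. Then
\[
\log\cov(Y,e^{-5t/4})\leq\frac{\nu t}{3}+C|Q|\frac{\log t}{\sqrt t}.
\]

\smallskip\noindent
$S_r$: Let $t\geq C$ and $\delta>0$. Then, as $R\to\infty$ and uniformly in $\Psi$,
\[
\frac1{|Q|}\log\cov\bigl(Z(\tfrac12e^{-t}),\delta\bigr)\leq\frac{7p\log\Lambda}{r}+C\frac{\log t}{\sqrt t}+o(1).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main} from $S_r$]
Fix $\delta>0$ and apply Proposition \ref{prop:modes}. Cover $Z(M'\eps)$ by sets of diameter $\delta/(2M')$, using $S_r$ with $t=-\log(2M'\eps)$, and pull this cover back to $B_R(z,\eps)$. By \eqref{eq:determine}, two points of one piece satisfy $\dd(T^gx,T^gx')\leq\delta$ whenever $M'e^{-\beta\partial(g)}\leq\delta/2$.

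Only $O(R^d)$ elements $g\in Q$ fail this condition, with a constant depending on $\delta$. For each of them, subdivide the pieces according to the position of $T^gx$ in a fixed finite cover of $K$ of diameter $\delta$. This multiplies the number of pieces by $e^{o(|Q|)}$, and the new pieces have $\dd_R$-diameter at most $\delta$. The theorem follows, since the $p$ and $\Lambda$ of our causal system depend only on $\mathcal D$.
\end{proof}

\section{The step \texorpdfstring{$F_r$}{F}}
We use Lemma \ref{lem:minor} twice. The first use leaves $q$ functions of only $n$ variables. The second selects at most $n$ of those functions, which can be done in at most $q^n$ ways.

In this section $H^*$ denotes a power $H^{O_r(1)}$, which may change from line to line. The constant $C$ is chosen last. The hypothesis $\rho\leq H^{-C}$ then ensures that $H^*\rho^{1/30}\leq1$ for each of the finitely many such powers that occur. Passing between maximum and Euclidean norms costs a factor $H^*$. Put $s=\rho^{r/3}$, and assume that $Y_m$ is not empty. In particular $|f(0)|\leq H^*\rho$.

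\subsection{Reparametrizing by the dominant functions}
Apply Lemma \ref{lem:minor} to $Df(0)$ with $k=\ell-n$. Let $I$ be the set of selected rows, and let $J$ be the set of the $n$ columns that were not selected. If $k=0$, nothing is selected. The map
\[
G(y)=(f_I(y),y_J)\in\R^{\ell-n}\times\R^n
\]
satisfies $\|DG(0)^{-1}\|\leq H^*$. By Lemma \ref{lem:ift},
\begin{equation}\label{eq:graph}
|y-y'|\leq H^*(\rho^r+|y_J-y'_J|),\qquad y,y'\in Y_m.
\end{equation}
If $n=0$ this finishes the proof, so let $n\geq1$. Put $\eta=2\rho^{13/10}$. By \eqref{eq:graph}, it suffices to cover the projection $\{y_J:y\in Y_m\}$ by the required number of sets of diameter $3\eta$. If $m\geq n$, a grid in $[-\rho,\rho]^n$ does this. So assume $m<n$.

By Lemma \ref{lem:ift}, $G^{-1}$ is defined on a ball of radius $1/H^*$ around $0$, and its derivatives up to order $r$ are at most $H^*$. Define
\[
\psi(x)=G^{-1}(0,x),\qquad\tilde f=f\circ\psi,\qquad x\in\R^n,\ |x|\leq\rho.
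\]
Let $y\in Y_m$ and $x=y_J$. Then $|y-\psi(x)|\leq H^*\rho^r$. Hence
\[
|\tilde f(x)|\leq H^*\rho^r,\qquad\rk_{s/2}Df(\psi(x))\geq\ell-m.
\]
With the rows $I$ listed first, the derivative of $f\circ G^{-1}$ at $(0,x)$ is
\[
\begin{pmatrix}1&0\\X&D\tilde f_{I^c}(x)\end{pmatrix}
=\begin{pmatrix}1&0\\X&1\end{pmatrix}\begin{pmatrix}1&0\\0&D\tilde f_{I^c}(x)\end{pmatrix},\qquad\|X\|\leq H^*.
\]
The first factor on the right, the matrix $DG$ and their inverses have norm at most $H^*$. So the second factor has at least $\ell-m$ singular values not smaller than $s/H^*$. Its identity block has size $\ell-n$, and therefore
\[
\rk_{s/H^*}D\tilde f(x)\geq n-m.
\]

\subsection{Selecting the remaining equations}
Let $P:\R^n\to\R^q$ be the Taylor polynomial of $\tilde f$ at $0$ of degree $r-1$. Its derivatives are at most $H^*$ on the unit ball. For $|x|\leq\rho$ we have
\[
|P(x)-\tilde f(x)|\leq H^*\rho^r,\qquad\|DP(x)-D\tilde f(x)\|\leq H^*\rho^{r-1}\leq H^*\rho^{1/3}s.
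\]
Thus for $y\in Y_m$ and $x=y_J$,
\[
|P(x)|\leq H^*\rho^r,\qquad\rk_{s/H^*}DP(x)\geq n-m.
\]
By Lemma \ref{lem:minor} there are a set $I'$ of $n-m$ components of $P$ and a set of $n-m$ variables whose Jacobian matrix at $x$ has an inverse of norm at most $\kappa=H^*/s$. Freeze the other $m$ variables and apply Lemma \ref{lem:ift} to $P_{I'}$. The image contains a ball of radius $s^2/H^*$ around $P_{I'}(x)$. Since $|P_{I'}(x)|\leq H^*s^3$, this ball contains $0$. We obtain a point $x'$ such that $P_{I'}(x')=0$, the derivative $DP_{I'}(x')$ is onto, and
\[
|x-x'|\leq H^*s^2\leq H^*\rho^{4/3}\leq\eta.
\]

So the projection of $Y_m$ lies within $\eta$ of the union of the regular zero sets of the maps $P_{I'}$ in $[-2\rho,2\rho]^n$. There are at most $q^n$ choices of $I'$. By Lemma \ref{lem:zeros}, the projection is covered by at most
\[
q^n(2n)^{O_r(1)n}(2\rho/\eta)^m\leq(2\ell q)^{O_r(1)n}\rho^{-m/3}
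\]
sets of diameter $3\eta$. This proves $F_r$. \qed

\section{The step \texorpdfstring{$F_r\to B_r$}{F to B}}
Here $C$ denotes constants $O_{d,r,p,A,\beta,M}(1)$, and $t$ is large in terms of the same parameters. Put
\[
\rho=e^{-t},\qquad s=\rho^{r/3},\qquad H=e^{\sqrt t},
\]
and fix a point $z\in Y$.

\subsection{Reduction to blocks}
Partition $Q$ into boxes $B$ whose sides have between $t^4$ and $3t^4$ sites. Let $B^\circ$ be the set of sites of $B$ at distance more than $t^2$ from $\Z^{d+1}\setminus B$. Put $\ell_B=p|B|$ and $q_B=p|B^\circ|$. Then
\begin{equation}\label{eq:boundary}
1\leq q_B\leq\ell_B\leq t^C,\qquad\sum_B(\ell_B-q_B)\leq C|Q|/t^2.
\end{equation}
For $y\in(\R^p)^B$ with $|y|<1/H$, extended by zero to $Q$, define
\[
f^B(y)=\bigl(\Phi_g(z+y)\bigr)_{g\in B^\circ}\in\R^{q_B}.
\]
For $w\in Y$, let $y_B=y_B(w)$ be the restriction of $w-z$ to $B$, so that $|y_B|\leq\rho$. The points $w$ and $z+y_B$ agree on $B$, and $\partial(g)>t^2$ for $g\in B^\circ$. Item (2) of Definition \ref{defn:causal} and the definition of $Z$ give
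\begin{equation}\label{eq:residual}
|f^B(y_B)|\leq(A+M)e^{-\beta t^2}\leq\rho^r.
\end{equation}

\begin{lem}\label{lem:blocks}
For $w\in Y$ and $\sigma\geq s$ we have
\[
\sum_B\df_\sigma Df^B(y_B)\leq\df_{2\sigma}D\Phi(w).
\]
\end{lem}
\begin{proof}
Let $L$ consist of the rows of $D\Phi(w)$ at the sites of $\bigcup B^\circ$. Let $L'$ be the block diagonal matrix with blocks $Df^B(y_B)$. By Remark \ref{rem:def} it is enough to show that $\|L-L'\|_2\leq s$. Put $\zeta=e^{-\beta t^2/2}$.

An entry of $L$ outside the blocks links sites with $|g-h|>t^2$, and is at most $Ae^{-\beta|g-h|}$ in absolute value. By the Schur test these entries form a matrix of norm at most $C\zeta$.

Inside a block, the entries of $L-L'$ are the partial derivatives at $y=0$ of
\[
y\mapsto\Phi_g(w+y)-\Phi_g(z+y_B+y),\qquad g\in B^\circ,\ y\in(\R^p)^B.
\]
For $|y|\leq\zeta$ this function is bounded by $A\zeta^2$, because its two arguments agree on $B$. Its second derivatives are at most $2M$. A difference quotient with step $\zeta$ shows that its first partial derivatives at $0$ are at most $C\zeta$. Since the blocks have size at most $t^C$, we conclude that $\|L-L'\|_2\leq t^C\zeta\leq s$.
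\end{proof}

\subsection{Counting}
Define
\[
n_B=\ell_B-\rk_{1/H}Df^B(0),\qquad m_B(w)=\ell_B-\rk_sDf^B(y_B(w)).
\]
By Lemma \ref{lem:det}, $\df_{2/H}D\Phi(z)\leq C|Q|/\sqrt t$. Apply Lemma \ref{lem:blocks} at $z$ with $\sigma=1/H$, and at $w$ with $\sigma=s$. Together with \eqref{eq:boundary} this gives
\begin{equation}\label{eq:sums}
\sum_Bn_B\leq C|Q|/\sqrt t,\qquad\sum_Bm_B(w)\leq\nu+C|Q|/t^2.
\end{equation}

Divide $Y$ into classes according to the vector $(m_B(w))_B$. The number of classes is at most $\prod_B(\ell_B+1)\leq\exp(C|Q|t^{-4}\log t)$. Fix one class. For large $t$, the hypotheses of $F_r$ hold for each $f^B$ with our $H$ and $\rho$. By \eqref{eq:residual}, the points $y_B(w)$ lie in the corresponding set $Y_{m_B}$.

The product of the covers given by $F_r$ covers the class by sets of diameter $\rho^{5/4}$. By \eqref{eq:boundary} and \eqref{eq:sums}, the logarithm of its size is at most
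\[
\sum_B\Bigl(Cn_B\log(2\ell_Bq_B)+\frac{m_Bt}3\Bigr)\leq C|Q|\frac{\log t}{\sqrt t}+\frac{\nu t}3+\frac{C|Q|}t.
\]
Summing over the classes proves $B_r$. \qed

\section{The step \texorpdfstring{$B_r\to S_r$}{B to S}}
Put $t_j=(5/4)^jt$, choose $J$ with $e^{-t_J}\leq\delta$, and let $R\geq2t_J^4$. Divide $Z(\frac12e^{-t})$ into classes according to the values of
\[
\nu_j(w)=\df_{2e^{-rt_j/3}}D\Phi(w),\qquad0\leq j<J.
\]
There are at most $(p|Q|+1)^J=e^{o(|Q|)}$ classes, since $J$ does not depend on $R$.

Let $Y$ be a nonempty class. It has diameter at most $e^{-t_0}$. Apply $B_r$ to $Y$ with parameter $t_0$, then to each resulting piece of $Y$ with parameter $t_1$, and so on. We get
\[
\log\cov(Y,\delta)\leq\frac13\sum_{j<J}\nu_jt_j+C|Q|\sum_{j\geq0}\frac{\log t_j}{\sqrt{t_j}}.
\]
The second sum is at most a constant multiple of $\log t/\sqrt t$.

To bound the first sum, take any $w\in Y$, and let $s_a$ be the singular values of $D\Phi(w)$. For large $t$ we have $2e^{-rt_j/3}\leq e^{-rt_j/4}$. So $s_a$ is counted in $\nu_j$ only if $t_j\leq\frac4r\log^+(1/s_a)$. The $t_j$ with this property form a geometric progression of ratio $5/4$, whose sum is at most five times its last term. By Lemma \ref{lem:det},
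\[
\frac13\sum_{j<J}\nu_jt_j\leq\frac{20}{3r}\sum_a\log^+(1/s_a)\leq\frac{7p\log\Lambda}{r}\,|Q|.
\]
This bound does not depend on $\delta$. It proves $S_r$, and with it Theorem \ref{thm:main}. \qed

\end{document}
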